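\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ad}{ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Three problems about automorphisms of free groups]
{Three problems about automorphisms of free groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_n$ be the free group of rank $n$. We solve, for every $n$, three
algorithmic problems that D.~Lee treated for $n=2$.

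We show that it is decidable whether an element of $F_n$ is potentially
positive.

We show that two nontrivial elements of $F_n$ are boundedly translation
equivalent exactly when the stabilizers of their conjugacy classes in
$\Aut(F_n)$ are commensurable. This condition is decidable, and so is
translation equivalence.

We give an algorithm that recognizes the fixed point groups of automorphisms
of $F_n$. Martino and Ventura conjectured that these subgroups are closed
under intersection. We prove that their conjecture is true for $n\le4$ and
false for every $n\ge5$.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F_n$ is the free group on $x_1,\dots,x_n$, with $n\ge2$. For
$w\in F_n$ we write $|w|$ for its reduced length, $[w]$ for its conjugacy
class, and $\|w\|$ for its {\it cyclic length}, the least length of an element
of $[w]$. The group of automorphisms that preserve $[w]$ is $\Stab[w]$. Maps
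are composed from right to left, and $\ad(c)$ is the map $y\mapsto cyc^{-1}$.
We use the following theorem of McCool \cite{mccool} several times.

\begin{lemma}\label{lem:mccool}
Given finitely many elements of $F_n$, one can compute a finite presentation,
with explicit automorphisms as generators, of the subgroup of $\Aut(F_n)$ that
fixes all of them. The same is true of $\Stab[w]$, given $w$.
\end{lemma}

Lee \cite{lee} studied problems F34a, F38c and F1b of the list \cite{bms} in
$F_2$, by means of a normal form for automorphisms that is special to rank two.
We solve the three problems in every rank. The first concerns a notion due to
Khan \cite{khan}.

\begin{definition}
An element of $F_n$ is positive if it lies in the submonoid generated by
$x_1,\dots,x_n$. It is potentially positive if some automorphism sends it to a
positive element.
\end{definition}

Algorithms that recognize potentially positive elements of $F_2$ were found by
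Goldstein \cite{goldstein}, by Lee, and by Silva and Weil \cite{sw}. Clark and
Goldstein \cite{cg} proved that the property is unaffected by adding
generators. For recent work see \cite{dkoo,shpilrain}; we know of no earlier
algorithm for any $n\ge3$.

In Section 2 we give an algorithm for all $n$, which runs in polynomial space
when $n$ is fixed. Like Silva and Weil, we use equations with rational
constraints. The new point is that automorphisms may be replaced by
endomorphisms that are invertible on homology modulo $2$, and that this
condition is a rational constraint.

The second problem comes from the work of Kapovich, Levitt, Schupp and
Shpilrain \cite{klss}.

\begin{definition}
Nontrivial elements $u,v\in F_n$ are translation equivalent if the ratio
$\|\phi(u)\|/\|\phi(v)\|$ equals $1$ for all $\phi\in\Aut(F_n)$. They are
boundedly translation equivalent if this ratio and its reciprocal are bounded
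functions of $\phi$.
\end{definition}

Lee decided both relations in $F_2$ \cite{lee0,lee}. In higher rank, Kapovich
and Lustig \cite{kl} showed that any two filling elements are boundedly
translation equivalent.

In Section 3 we prove that $\|\phi(v)\|/\|\phi(u)\|$ is bounded above if and
only if $[v]$ has a finite orbit under $\Stab[u]$ (Theorem~\ref{thm:dom}). This
decides bounded translation equivalence in every rank. We also decide
translation equivalence in every rank (Theorem~\ref{thm:te}).

The third problem is about fixed points. For a map or a set of maps $S$, let
$\Fix S$ be the subgroup of elements fixed by $S$.

\begin{definition}
A subgroup of a free group $F$ is a fixed point group if it equals $\Fix\phi$
for some $\phi\in\Aut(F)$. It is auto-fixed if it equals $\Fix S$ for some
$S\subseteq\Aut(F)$.
\end{definition}

Fixed point groups in $F_n$ have rank at most $n$ \cite{bh}, as do auto-fixed
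subgroups \cite{dv}, and a basis of $\Fix\phi$ can be computed from $\phi$
\cite{bm}. Ventura \cite{ventura} gave an algorithm that recognizes auto-fixed
subgroups. Martino and Ventura \cite{mv} conjectured that every auto-fixed
subgroup is a fixed point group, and showed that it is at least a free factor
of one. The conjecture is known for $n=2$, and for $n=3$ by Martino
\cite{martino}. Whenever it holds, Ventura's algorithm solves F1b. The general
recognition problem and the conjecture are Problems 2 and 3 of \cite{ventura}.

In Section 4 we give an algorithm that recognizes fixed point groups in every
rank (Algorithm~\ref{alg:fix}). We then settle the conjecture: all auto-fixed
subgroups of rank $k$ in $F_n$ are fixed point groups if and only if $k\le2$ or
$k\ge n-1$ (Theorem~\ref{thm:mv}). The counterexamples, which begin in $F_5$,
are explicit, and their verification is independent of the rest of the paper.
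We obtain no complexity bound for the algorithm of Section 4.

\section{Potential positivity in $F_n$}

A subset of $F_n$ is {\it rational} if it is the image of a regular language
over $\{x_1^{\pm1},\dots,x_n^{\pm1}\}$. The positive elements, the cyclically
reduced elements, and any coset of a subgroup of finite index form rational
subsets. A {\it rational constraint} requires an unknown to lie in a rational
subset, given by a finite automaton.

\begin{lemma}[Diekert--Guti\'errez--Hagenah \cite{dgh}]\label{lem:dgh}
It is decidable in polynomial space whether a finite system of equations with
rational constraints has a solution in $F_n$.
\end{lemma}

Let $N$ be the kernel of the natural map $F_n\to(\Z/2)^n$. Call an endomorphism
of $F_n$ {\it regular} if it induces an automorphism of $F_n/N$. Every
automorphism is regular. The image of a regular endomorphism is a free group
generated by $n$ elements that maps onto $(\Z/2)^n$, so it has rank $n$. Since
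$F_n$ is Hopfian, regular endomorphisms are injective.

\begin{theorem}\label{thm:pos}
Let $u_1,\dots,u_k\in F_n$. Some automorphism makes all the $u_j$ positive if
and only if some regular endomorphism does.
\end{theorem}

The theorem and Lemma~\ref{lem:dgh} justify the following algorithm. For fixed
$n$ it runs in polynomial space.

\begin{algorithm}
Let $u_1,\dots,u_k\in F_n$ be given. For each ordered basis
$(b_1N,\dots,b_nN)$ of $F_n/N$, decide whether the system
\[
Y_j=u_j(X_1,\dots,X_n),\qquad Y_j\text{ is positive},\qquad X_i\in b_iN
\]
has a solution, where $1\le i\le n$ and $1\le j\le k$. An automorphism making
all the $u_j$ positive exists if and only if one of these systems is solvable.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
One implication is clear. Suppose that $h$ is regular and that every $h(u_j)$
is positive. Consider the Stallings graph of $h(F_n)$. Its edges are oriented
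and labelled by the $x_i$, and $h(u_j)$ is the label of a closed path at the
base vertex that follows the orientation of every edge it crosses.

Choose a maximal tree in the graph. The oriented edges outside the tree give a
basis of $h(F_n)$, which has $n$ elements $y_1,\dots,y_n$ because $h$ is
injective. A closed path is written in this basis by listing the edges outside
the tree that it crosses. Hence $h(u_j)$ is a positive word in the $y_i$. If
$\theta\colon h(F_n)\to F_n$ is the isomorphism $y_i\mapsto x_i$, then
$\theta h$ is an automorphism and every $\theta h(u_j)$ is positive.
\end{proof}

\section{Bounded translation equivalence in $F_n$}

We first recall the canonical JSJ tree, which is also the main tool of
Section~4. See Guirardel and Levitt \cite[\S9]{gl17} and
\cite[\S\S3.3, 4]{gl15}. The stabilizer of a vertex $p$ is written $G_p$.

\begin{lemma}\label{lem:jsj}
Let $G$ be a nonabelian free group of finite rank, and let $H$ be a finitely
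generated subgroup that lies in no proper free factor. Then $G$ acts, with
finite quotient, on a simplicial tree $J$ (possibly a point) in which $H$ fixes
a vertex, and the following hold.
\begin{itemize}
\item[(J1)] Each vertex is either \emph{cyclic}, with a maximal cyclic subgroup
of $G$ as stabilizer, or has a finitely generated nonabelian stabilizer. Each
edge joins vertices of different kinds and has infinite cyclic stabilizer.
Distinct vertices have distinct stabilizers.
\item[(J2)] Each noncyclic vertex is \emph{rigid} or a \emph{surface vertex}.
The stabilizer of a rigid or cyclic vertex fixes a point in every simplicial
$G$-tree with cyclic edge stabilizers in which $H$ fixes a point. The
stabilizer $G_p$ of a surface vertex is the fundamental group of a compact
surface. The stabilizers of the edges at $p$ are boundary subgroups, every
conjugate of $H$ in $G_p$ lies in a boundary subgroup, and every boundary
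subgroup arises in one of these two ways.
\item[(J3)] An automorphism $\phi$ of $G$ that preserves the conjugacy class of
$H$ acts on $J$, preserving the types of vertices, with
$\phi(gp)=\phi(g)\phi(p)$.
\item[(J4)] If $p$ is rigid, the automorphisms of $G$ that fix $p$ and agree on
$H$ with an inner automorphism have finite image in $\Out(G_p)$.
\end{itemize}
\end{lemma}

The {\it path group} of the graph of groups $J/G$ is generated by the vertex
groups and one letter $e$ for each edge, subject to $e^{-1}c_ee=c'_e$. Here
$c_e$ and $c'_e$ are the images of a generator of the edge group in the initial
and terminal vertex groups. The group $G$ is the subgroup of loops at a base
vertex, and is a retract of the path group. The substitution
$e\mapsto c_e^{k}e$ induces an automorphism of $G$, called a {\it Dehn twist}.
It is the identity on the base vertex group and a conjugation on every vertex
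group. Similarly, a homeomorphism of the surface at a vertex that fixes the
boundary pointwise extends, by the identity on the rest of a graph of spaces,
to an automorphism of $G$.

The next lemma combines the compactness theorem of Culler and Morgan \cite{cm}
with Guirardel's approximation theorem \cite[Theorem 1]{guirardel}, in the form
that keeps a given elliptic element elliptic (compare \cite[\S4]{solie}).

\begin{lemma}\label{lem:approx}
Let $G$ be a nonabelian free group of finite rank. Let $\ell\ne0$ be a
pointwise limit of translation length functions of free actions of $G$ on
simplicial metric trees, and suppose that $\ell(u)=0$. Then $\ell$ is also a
pointwise limit of translation length functions of actions on simplicial metric
trees that have cyclic (possibly trivial) edge stabilizers and in which $u$
fixes a point.
\end{lemma}

We need one more standard fact.

\begin{lemma}\label{lem:helly}
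Let $S\subset F_n$ be finite, and suppose that $\|s\|\le L$ and $\|ss'\|\le L$
for all $s,s'\in S$. Then there is $c\in F_n$ with $|csc^{-1}|\le L+1$ for all
$s\in S$.
\end{lemma}

\begin{proof}
In the Cayley tree, the points moved at most $L$ by $s\ne1$ form the
$(L-\|s\|)/2$-neighborhood of the axis of $s$. If the axes of $s$ and $s'$ are
at distance $d>0$, then $\|ss'\|=\|s\|+\|s'\|+2d$. So these subtrees meet
pairwise, and hence have a common point. Take a vertex within $1/2$ of it.
\end{proof}

The following estimate is a form of the Rips--Sela shortening argument; a
closely related statement underlies Sela's treatment of solid limit groups
\cite[\S10]{sela}. We prove the version that we need.

\begin{proposition}\label{prop:linear}
Let $G$ be free with finite basis $Y$, and let $u\in G$ lie in no proper free
factor. There is a constant $C$ with the following property. For every
injective homomorphism $h\colon G\to F_n$, there are $c\in F_n$ and an
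automorphism $\alpha$ of $G$ preserving $[u]$ such that
\[
|c\,h\alpha(y)\,c^{-1}|\le C\,\|h(u)\|\qquad\text{for all }y\in Y.
\]
\end{proposition}

\begin{proof}
The case of cyclic $G$ is trivial. Otherwise take the tree $J$ for
$H=\langle u\rangle$, and fix a finite generating set for each vertex group of
$J/G$. Let $W$ be the finite set consisting of the generators of each rigid or
cyclic vertex group, their pairwise products, and a generator for each boundary
component of each surface. Put $\mu(h)=\max_{w\in W}\|h(w)\|\ge1$. Implied
constants below do not depend on $h$. It suffices to prove two claims.

\step{Claim A.} {\it There are $c\in F_n$ and $\alpha\in\Aut(G)$, preserving
$[u]$ and every $[w]$ with $w\in W$, such that
$|c\,h\alpha(y)\,c^{-1}|=O(\mu(h))$ for $y\in Y$.}
\medskip

Write $\mu=\mu(h)$. We first arrange that, for each vertex group, the images of
its generators are simultaneously conjugate to words of length $O(\mu)$. At
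rigid and cyclic vertices this already holds, by Lemma~\ref{lem:helly}.

Let $\Sigma$ be the surface at a vertex. Realize $h|_{\pi_1\Sigma}$ by a map
from $\Sigma$ to the rose that is cyclically reduced on each boundary component
and transverse to the midpoints of the petals. Since $h$ is injective, each
circle in the preimage of the midpoints bounds a disc, and so can be removed.
There remain $O(\mu)$ disjoint arcs. Each complementary region is
$\pi_1$-injective in $\Sigma$ and maps to a contractible set, so it is a disc.

Some subfamily of the arcs therefore cuts $\Sigma$ into a single disc. The
basis of $\pi_1\Sigma$ dual to this subfamily is represented by loops that
cross each of the $O(\mu)$ arcs at most twice. Up to a common conjugation,
their images have length $O(\mu)$. There are only finitely many arc systems
that cut $\Sigma$ into one disc, up to isotopy and homeomorphisms fixing
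$\partial\Sigma$ pointwise. After precomposing $h$ with the automorphism
induced by such a homeomorphism, we may assume that the dual basis belongs to a
fixed finite list. The chosen generators of $\pi_1\Sigma$ then satisfy the
required bound. This step preserves $[u]$ and the classes $[w]$, and changes
$h$ on each other vertex group only by a conjugation.

Now extend $h$ to the path group, and choose $d_p\in F_n$ that conjugates the
images of the generators at $p$ to words of length $O(\mu)$. Put
$h'=\ad(d_p)h$ on $G_p$, and $h'(e)=d_ph(e)d_q^{-1}$ for an edge $e$ from $p$
to $q$. Then $h'$ is a homomorphism whose restriction to $G$ is conjugate to
$h$. The nontrivial words $h'(c_e)$ and $h'(c'_e)$ have length $O(\mu)$, so
they are conjugate by a word of length $O(\mu)$. This word differs from $h'(e)$
by a power of the root of $h'(c_e)$. Hence $|h'(c_e^{k_e}e)|=O(\mu)$ for some
integer $k_e$. Precomposing with these Dehn twists makes the images of all
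generators of the path group have length $O(\mu)$. This proves Claim A.

\step{Claim B.} {\it $\mu(h)=O(\|h(u)\|)$.}
\medskip

Suppose that $\|h_i(u)\|/\mu(h_i)\to0$ along a sequence $h_i$. The
modifications in Claim A change neither quantity, so we may assume that
$|h_i(y)|=O(\mu(h_i))$ for $y\in Y$. A subsequence of the functions
$g\mapsto\|h_i(g)\|/\mu(h_i)$ then converges pointwise to a function $\ell$
with $\ell(u)=0$ and $\max_W\ell=1$. By (J2), every element of $W$ fixes a
point in each of the trees provided by Lemma~\ref{lem:approx}. Hence $\ell$
vanishes on $W$, a contradiction.
\end{proof}

The main result of the section follows.

\begin{theorem}\label{thm:dom}
Let $u,v\in F_n$ be nontrivial. The ratio $\|\phi(v)\|/\|\phi(u)\|$ is bounded
above for $\phi\in\Aut(F_n)$ if and only if the orbit of $[v]$ under $\Stab[u]$
is finite.
\end{theorem}

\begin{proof}
If the ratio is bounded, then $\|\phi(v)\|$ is bounded on $\Stab[u]$, so the
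orbit is finite. Conversely, assume that the orbit is finite. Let $A$ be the
smallest free factor containing $u$. Applying an automorphism to $u$ and $v$,
we may assume that $A$ is generated by some of the $x_i$.

\step{Case 1.} {\it $v$ is conjugate into $A$.}
\medskip

We may take $v\in A$. Given $\phi$, apply Proposition~\ref{prop:linear} to
$h=\phi|_A$. The resulting $\alpha\in\Aut(A)$ extends to an element of
$\Stab[u]$, and
\[
\|\phi(v)\|=\|h\alpha(\alpha^{-1}(v))\|\le C\,\|\phi(u)\|\,\|\alpha^{-1}(v)\|.
\]
The last factor takes only finitely many values.

\step{Case 2.} {\it $v$ is not conjugate into $A$.}
\medskip

Some basis letter $t\notin A$ occurs in the cyclic reduction of $v$. Let $K$ be
generated by the other basis letters, and write this cyclic reduction as
$t^{\epsilon_1}k_1\cdots t^{\epsilon_m}k_m$, with $\epsilon_i=\pm1$, $k_i\in K$
and indices modulo $m$. For $k\in K$, the automorphism $t\mapsto tk^j$ fixes
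$u$ and causes no cancellation of letters $t^{\pm1}$. It replaces $k_i$ by
\[
k^jk_i,\qquad k_ik^{-j},\qquad k^jk_ik^{-j},\qquad k_i,
\]
according as $(\epsilon_i,\epsilon_{i+1})$ is $(1,1)$, $(-1,-1)$, $(1,-1)$ or
$(-1,1)$. In the third case $k_i\ne1$. If $n\ge3$, choose $k\ne1$ commuting
with no nontrivial $k_i$. The cyclic length of the image of $v$ then tends to
infinity with $j$, contrary to our assumption.

So $n=2$ and $A=K=\langle a\rangle$. Taking $k=a$ shows that the $\epsilon_i$
alternate, so $v$ is conjugate into $\langle a,ta^{-1}t^{-1}\rangle$. By
Nielsen's theorem, $\|\phi(ata^{-1}t^{-1})\|=4$ for every $\phi\in\Aut(F_2)$.
By Lemma~\ref{lem:helly}, the elements $\phi(a)$ and $\phi(ta^{-1}t^{-1})$ are
simultaneously conjugate to words of length at most
$4\|\phi(a)\|+1\le5\|\phi(u)\|$. The ratio is therefore bounded.
\end{proof}

Let $I_n$ be the kernel of $\Aut(F_n)\to GL_n(\Z/3)$. Handel and Mosher
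\cite[Part II, Theorem 4.1]{hm} proved that a conjugacy class that is periodic
under an element of $I_n$ is fixed by it. So the orbit in
Theorem~\ref{thm:dom} is finite if and only if $\Stab[u]\cap I_n$ fixes $[v]$.

\begin{corollary}
For nontrivial $u,v\in F_n$, the following are equivalent:
\begin{itemize}
\item[(i)] $u$ and $v$ are boundedly translation equivalent;
\item[(ii)] $\Stab[u]\cap\Stab[v]$ has finite index in $\Stab[u]$ and in
$\Stab[v]$;
\item[(iii)] $\Stab[u]\cap I_n=\Stab[v]\cap I_n$.
\end{itemize}
\end{corollary}

\begin{algorithm}
Given nontrivial $u,v\in F_n$, compute generators of $\Stab[u]\cap I_n$ and of
$\Stab[v]\cap I_n$, using Lemma~\ref{lem:mccool} and Schreier's method. Then
$u$ and $v$ are boundedly translation equivalent if and only if all these
generators fix both $[u]$ and $[v]$.
\end{algorithm}

Exact equality of lengths can be decided by the method of Section 2.

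\begin{theorem}\label{thm:te}
Translation equivalence is decidable in $F_n$ for every $n$.
\end{theorem}

\begin{proof}
By \cite{klss}, translation equivalent elements satisfy $\|h(u)\|=\|h(v)\|$ for
every injective endomorphism $h$. So $u$ and $v$ are translation equivalent if
and only if this equality holds for all regular $h$. Equivalently, for each
ordered basis $(b_iN)$ of $F_n/N$, we must have $|U|=|V|$ in every solution of
\[
u(X_1,\dots,X_n)=YUY^{-1},\qquad v(X_1,\dots,X_n)=ZVZ^{-1}
\]
with $X_i\in b_iN$ and with $U,V$ cyclically reduced.

We use the description of solution sets due to Ciobanu, Diekert and Elder
\cite{cde}, in the version with rational constraints \cite{de}. It constructs a
finite alphabet $D$, letters $c,d\in D$, and a finite automaton with
transitions labelled by endomorphisms of the free monoid $D^*$. The pairs of
reduced words $(U,V)$ occurring in solutions are exactly the pairs
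$(f(c),f(d))$, where $f=f_1\cdots f_m$ is the label of an accepting path.

Put $\lambda_f=(|f(y)|)_{y\in D}\in\mathbb Q^D$. Then $\lambda_{ff'}$ is
obtained from $\lambda_f$ by a linear map that depends only on $f'$. For each
state, consider the span of the vectors $\lambda_f$ over all paths from an
initial state to that state. These spans are computed by applying the
transition maps until no dimension increases. It remains to check that the
coordinates $c$ and $d$ agree on the span at each final state.
\end{proof}

\section{Fixed point groups of automorphisms of $F_n$}

Let $H\le F_n$ be finitely generated. If $H$ is trivial, it is fixed by the
automorphism inverting every $x_i$ and is its whole fixed point group.
Auto-fixed subgroups are closed under taking roots, and a maximal cyclic
subgroup $\langle w\rangle$ equals $\Fix\ad(w)$. This disposes of cyclic $H$.

Let $F$ be the smallest free factor of $F_n$ containing $H$; it is computable
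\cite{mvw}. Every automorphism that fixes $H$ pointwise preserves $F$. An
automorphism of $F$ extends to $F_n$ with no new fixed points, by inverting a
basis of a complement. So $H$ is a fixed point group, or is auto-fixed, in
$F_n$ if and only if it is so in $F$.

We therefore assume that $H$ is noncyclic and lies in no proper free factor of
$F$. Put
\[
\Gamma=\{\phi\in\Aut(F): H\le\Fix\phi\},
\]
and let $J$ be the tree of Lemma~\ref{lem:jsj} for $H\le F$. The use of this
tree to study the finite orbits of $\Gamma$ goes back to Ould Houcine and
Vallino \cite{ov}. The group $H$ fixes a unique vertex $r$, which is rigid and
is fixed by $\Gamma$. The boundary subgroups at a surface vertex are exactly
the incident edge groups. Hence an element of $\Inn(F)\Gamma$ that fixes such a
vertex acts on its group as a homeomorphism of the surface.

We recall some standard facts about compact surfaces with nonempty boundary and
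negative Euler characteristic. Isotopies need not fix the boundary. The pair of
pants and the two-holed projective plane have finite mapping class groups. The
one-holed Klein bottle has a unique isotopy class of nonseparating two-sided
simple closed curves, with a pair of pants as complement. Every other such
surface carries two independent pseudo-Anosov classes, and we call it
{\it large}.

Refine $J$ by splitting each one-holed Klein bottle along its distinguished
curve, with a cyclic vertex in the middle of each new edge. The refined tree,
still called $J$, satisfies (J1) and (J3). Each noncyclic vertex $p$ is now
either a large surface vertex, or is {\it stiff}, meaning that its stabilizer
in $\Inn(F)\Gamma$ has finite image in $\Out(G_p)$.

Delete the large vertices and their open edges, and let $J_0$ be the component
that contains $r$. Its stabilizer in $F$ is
\[
P=\{g\in F: gr\in J_0\}.
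\]
This subgroup contains $H$ and is invariant under $\Gamma$.

\begin{lemma}\label{lem:pa}
For every $\phi\in\Gamma$ there is $\phi'\in\Gamma$ with
$\Fix\phi'=P\cap\Fix\phi$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be large. Its mapping classes represented by homeomorphisms fixing
$\partial\Sigma$ pointwise form a subgroup $M$ of finite index. Every coset
$fM$ contains a pseudo-Anosov class. Indeed, the mapping class group acts on
the hyperbolic curve graph of $\Sigma$, or of its orientation cover, and the
loxodromic elements are the pseudo-Anosov classes \cite{mm}. The action of $M$
is nonelementary, so there is a loxodromic $h\in M$ whose attracting and
repelling points satisfy $f(h^+)\ne h^-$. Then $fh^j$ is loxodromic for large
$j$.

At each large vertex of $J/F$ fixed by $\phi$, compose $\phi$ with a
homeomorphism fixing the boundary so that the induced mapping class becomes
pseudo-Anosov. These homeomorphisms induce the identity on $P$. We obtain
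$\phi'\in\Gamma$ that agrees with $\phi$ on $P$.

Suppose that $\phi'$ fixes some $g\notin P$. Then it fixes the segment
$[r,gr]$, which has a large vertex $p$ in its interior. So $\phi'$ preserves
the stabilizers of two edges at $p$, and these are distinct boundary subgroups
by (J1). Thus $\phi'^2$ fixes a nonabelian subgroup of $G_p$ pointwise, and so
fixes a nonperipheral element. This is impossible for a pseudo-Anosov class.
\end{proof}

Let $\Gamma_0$ consist of those $\delta\in\Gamma$ that agree on $G_p$, for
every stiff vertex $p$, with an inner automorphism $\ad(c_p(\delta))$ of $F$.
This is a normal subgroup of $\Gamma$. It has finite index, because $J/F$ is
finite and the vertices in question are stiff. The element $c_p(\delta)$ is
unique, since $G_p$ is nonabelian. Consequently
\begin{equation}\label{eq:cocycle}
c_r(\delta)=1,\qquad c_{gp}(\delta)=\delta(g)c_p(\delta)g^{-1},\qquad
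c_p(\delta\delta')=\delta(c_p(\delta'))c_p(\delta).
\end{equation}
Suppose that stiff vertices $p,q$ are adjacent to a cyclic vertex $z$. By
uniqueness of roots, $\delta$ agrees on $G_z$ with both $\ad(c_p(\delta))$ and
$\ad(c_q(\delta))$. Since $G_z$ is its own centralizer,
\[
\tau_{pq}(\delta):=c_p(\delta)^{-1}c_q(\delta)\in G_z.
\]

\begin{lemma}\label{lem:tau}
(i) Each $\tau_{pq}\colon\Gamma_0\to G_z\cong\Z$ is a homomorphism, and only
finitely many subgroups of $\Gamma_0$ occur as kernels of these maps.

(ii) Let $g\in P$, and let $r=p_0,z_1,p_1,\dots,z_k,p_k=gr$ be the vertices of
$[r,gr]$. Then $\delta\in\Gamma_0$ fixes $g$ if and only if
$\tau_{p_{i-1}p_i}(\delta)=1$ for all $i$.
\end{lemma}

\begin{proof}
By (\ref{eq:cocycle}),
\[
\tau_{pq}(\delta\delta')
=c_p(\delta)^{-1}\delta(\tau_{pq}(\delta'))c_q(\delta)
=\tau_{pq}(\delta')\tau_{pq}(\delta).
\]
Also $\tau_{gp,gq}=g\tau_{pq}g^{-1}$ for $g\in F$, and $c_{gq}=c_q$ for
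$g\in G_z$. So the kernel of $\tau_{pq}$ depends only on the $F$-orbits of the
edges $pz$ and $qz$. This proves (i).

For (ii), abbreviate $c_{p_i}(\delta)$ to $c_i$. We have $c_0=1$ and
$c_k=\delta(g)g^{-1}$, which gives one implication. Conversely, suppose that
$\delta(g)=g$ and that $i$ is least with $c_i\ne1$. Then $0<i<k$ and
$c_i\in G_{z_i}$. The automorphism $\delta$ fixes $[r,gr]$, so it preserves
$G_{z_{i+1}}$, on which it acts as $\ad(c_i)$. Hence $c_i\in G_{z_{i+1}}$. But
distinct maximal cyclic subgroups intersect trivially.
\end{proof}

\begin{corollary}\label{cor:finite}
(i) The group $\Gamma_0$ acts on $P$ through a finitely generated abelian
group.

(ii) The subgroups $P\cap\Fix\phi$, with $\phi\in\Gamma$, fall into finitely
many $\Gamma$-orbits.

(iii) The subgroup $R=P\cap\Fix\Gamma_0$ is a fixed point group in $F$.
\end{corollary}

\begin{proof}
Part (i) is immediate from Lemma~\ref{lem:tau}. For (iii), choose
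$\delta\in\Gamma_0$ outside the kernel of every nontrivial $\tau_{pq}$. Then
$P\cap\Fix\delta=R$, and Lemma~\ref{lem:pa} applies.

For (ii), let $m=[\Gamma:\Gamma_0]$. By Lemma~\ref{lem:tau}, there are only
finitely many possibilities for $K=P\cap\Fix\phi^m$. The automorphism $\phi$
preserves $K$ and has finite order on it, and $P\cap\Fix\phi=\Fix(\phi|_K)$. By
(i), the stabilizer of $K$ in $\Gamma$ acts on $K$ through a finitely generated
virtually abelian group. Such a group has finitely many conjugacy classes of
elements of finite order, and (ii) follows.
\end{proof}

We can now show that a negative answer to problem F1b always has a finite
certificate. It can be checked without computing $J$.

\begin{theorem}\label{thm:cert}
With $H$, $F$ and $\Gamma$ as above, $H$ fails to be a fixed point group if and
only if there are a normal subgroup $\Delta$ of finite index in $\Gamma$ and
elements $g_1,\dots,g_l\in F\setminus H$ such that
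\begin{itemize}
\item[(a)] $[\Delta,\Delta]$ fixes every $g_i$;
\item[(b)] each $\phi\in\Gamma$ fixes $\delta(g_i)$ for some $i$ and some
$\delta\in\Delta$.
\end{itemize}
Given the $g_i$, and given $\Delta$ as the kernel of a homomorphism from
$\Gamma$ to a finite group, it is decidable whether (a) and (b) both hold.
\end{theorem}

\begin{proof}
The set $F\setminus H$ is invariant under $\Gamma$, so (b) implies that $H$ is
not a fixed point group. Conversely, suppose that $H$ is not a fixed point
group. By Lemma~\ref{lem:pa}, every subgroup $P\cap\Fix\phi$ with
$\phi\in\Gamma$ properly contains $H$. Take one such subgroup from each of the
finitely many $\Gamma$-orbits, and choose in it an element outside $H$. Let the
$g_i$ be the images of the chosen elements under a set of coset representatives
of $\Gamma_0$. Then (a) and (b) hold with $\Delta=\Gamma_0$.

We turn to decidability. Let $S_i$ be the stabilizer of $g_i$ in $\Gamma$.
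Lemma~\ref{lem:mccool} gives a presentation of $\Gamma$ and generators of
$S_i$, which a search expresses in the generators of $\Gamma$. The
Reidemeister--Schreier method gives a presentation of $\Delta$ and generators
of $S_i\cap\Delta$. Condition (a) says that each $S_i\cap\Delta$ is normal in
$\Delta$ and contains the commutators of the generators of $\Delta$. This is
tested by applying finitely many automorphisms to $g_i$.

Assume (a). Write $M=\Delta/[\Delta,\Delta]$ additively, with $\Gamma$ acting
by conjugation, and let $M_i$ be the image of $S_i\cap\Delta$. We test (b) on
each coset $\Delta\gamma$ separately. For each $i$ such that $S_i$ meets this
coset, find $\delta_i\in\Delta$ with $\delta_i\gamma\in S_i$. Since $S_i$
contains $[\Delta,\Delta]$, an element $\delta\gamma$ lies in a
$\Delta$-conjugate of $S_i$ if and only if the image of $\delta$ in $M$ lies in
\[
\bar\delta_i+M_i+(1-\gamma)M.
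\]
So (b) asks whether finitely many explicit cosets cover the finitely generated
abelian group $M$. By B.~H.~Neumann's lemma \cite{neumann}, cosets of subgroups
of infinite index can be omitted from a finite cover of a group. What remains
is a computation in a finite quotient of $M$.
\end{proof}

\begin{algorithm}\label{alg:fix}
Let a finitely generated subgroup $H\le F_n$ be given. If $H$ is cyclic, answer
yes exactly when it is trivial or maximal cyclic. Otherwise compute $F$ and
$\Gamma$, and run two searches in parallel. The first lists the elements $\phi$
of $\Gamma$, computes $\Fix\phi$ by \cite{bm}, and answers yes if
$\Fix\phi=H$. The second lists the tuples $(\Delta,g_1,\dots,g_l)$ and answers
no if one of them satisfies (a) and (b). By Theorem~\ref{thm:cert}, exactly one
search stops, and its answer says whether $H$ is a fixed point group.
\end{algorithm}

An extension $H\le A$ is {\it algebraic} if $H$ lies in no proper free factor
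of $A$. By Takahasi's theorem, a finitely generated $H\le F_n$ has finitely
many algebraic extensions in $F_n$. They are computable, and one can decide
which of them are retracts of $F_n$ \cite{mvw}. The reduction in
\cite[\S3.2]{ventura} now settles the other half of Problem 2 of that paper.

\begin{corollary}
It is decidable whether a finitely generated subgroup $H\le F_n$ equals
$\Fix\phi$ for some endomorphism $\phi$.
\end{corollary}

\begin{proof}
It suffices to show that this happens exactly when $H$ is a fixed point group
in some algebraic extension $A$ that is a retract of $F_n$. Given such an $A$,
compose the retraction with an automorphism of $A$ having fixed point group
$H$. Conversely, let $H=\Fix\phi$. The subgroup $\bigcap_j\phi^j(F_n)$ is a
retract on which $\phi$ acts as an automorphism (see \cite[\S2]{ventura}). Take
for $A$ its smallest free factor containing $H$.
\end{proof}

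Finally, we determine when an auto-fixed subgroup must be a fixed point group.

\begin{theorem}\label{thm:mv}
(i) An auto-fixed subgroup of $F_n$ of rank $k\le2$ or $k\ge n-1$ is a fixed
point group.

(ii) If $3\le k\le n-2$, there are $\alpha,\beta\in\Aut(F_n)$ such that
$\Fix\alpha\cap\Fix\beta$ has rank $k$ and is not equal to $\Fix\phi$ for any
endomorphism $\phi$ of $F_n$.

In particular, the Martino--Ventura conjecture holds in $F_n$ if and only if
$n\le4$.
\end{theorem}

\begin{proof}[Proof of (i)]
We may assume that $H=\Fix\Gamma$ is noncyclic, and we keep the notation above.
We have $H\le R$, and by Corollary~\ref{cor:finite}(iii) we are done if $R=H$.
We use the theorem of Dyer and Scott \cite{ds} that the fixed subgroup of a
finite group of automorphisms of a free group is a free factor.

\step{Case 1.} {\it $k\ge n-1$.}
\medskip

Suppose that $R\ne H$, and choose $\gamma\in\Gamma$ acting nontrivially on $R$.
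As in \cite{mv}, we use Takahasi's theorem. Among the pointwise stabilizers in
$\Gamma$ of the algebraic extensions of $H$, consider those of infinite index.
By Neumann's lemma, some $\phi\in\gamma\Gamma_0$ lies in none of them.

Let $A$ be the smallest free factor of $\Fix\phi$ containing $H$. It is an
algebraic extension of $H$ fixed by $\phi$, so it is fixed pointwise by a
normal subgroup $\Gamma_1$ of finite index in $\Gamma$. The finite group
$\Gamma/\Gamma_1$ acts on $\Fix\Gamma_1$ with fixed subgroup $H$. Thus $H$ is a
free factor of $\Fix\Gamma_1$, and so of its subgroup $A$. Therefore $H=A$ is a
free factor of $\Fix\phi$.

Let $m=[\Gamma:\Gamma_0]$. On $\Fix\phi^m$, which contains $R$, the
automorphism $\phi$ is nontrivial of finite order. So $\Fix\phi$ is a proper
free factor of $\Fix\phi^m$, and has rank at most $n-1$ by \cite{bh}. Since its
free factor $H$ has rank at least $n-1$, we get $H=\Fix\phi$.

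\step{Case 2.} {\it $k=2$.}
\medskip

The group $\Gamma$ acts on $G_r$ through a finite group $Q$, with fixed
subgroup $H$. So $H$ is a free factor of $G_r$. We first show that $H=G_r$.
This is clear if $J$ is a point, so assume that it is not.

No vertex group of $J/F$ splits freely relative to its incident edge groups
together with, in the case of $G_r$, the subgroup $H$. Otherwise we could
refine $J$ and obtain a free splitting of $F$ relative to $H$. On the other
hand, if a graph of groups with infinite cyclic edge groups has free
fundamental group, then some vertex group splits freely relative to its
incident edge groups \cite[Theorem 18]{wilton}. This vertex group must be
$G_r$.

The Grushko decomposition of $G_r$ relative to its incident edge groups is thus
nontrivial, and $Q$ permutes the conjugacy classes of the factors that contain
these groups. The relative Stallings theorem of Hensel and Kielak
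\cite[\S2]{hk} then gives an action of $G_r\rtimes Q$ on a tree $T$, with no
global fixed point, such that $G_r$ acts freely on the edges and each of these
factors fixes a vertex. We take $T$ minimal and without inversions. By the
previous paragraph, $H$ fixes no point of $T$.

The fixed subtree $T^Q$ is nonempty and $H$-invariant, so it contains an edge
$e$. The orbit $G_re$ is $Q$-invariant. Collapse all other edges, and call the
result $T$ again; as before, $H$ fixes no point. An edge $ge$, with
$g\in G_r$, is fixed by $Q$ if and only if $g\in H$. So $H$ acts on $T^Q$ with
one orbit of edges and trivial edge stabilizers. Let $B$ and $B'$ be the
stabilizers in $G_r$ of the ends of $e$. Since $H$ has rank two, one of the
following holds, with $1\ne b\in B$ and $1\ne b'\in B'$:
\begin{itemize}
\item[(1)] $G_r=B*B'$ and $H=\langle b,b'\rangle$;
\item[(2)] $G_r=B*\langle t\rangle$, $B'=tBt^{-1}$ and
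$H=\langle b,b'\rangle$;
\item[(3)] $G_r=B*\langle t\rangle$, $B'=tBt^{-1}$ and $H=\langle b,t\rangle$.
\end{itemize}
Define $\theta\in\Aut(G_r)$ to be $\ad(b)$ on $B$. Let it be the identity on
$B'$ in (1), send $t$ to $tb^{-1}$ in (2), and fix $t$ in (3). Then $\theta$
fixes $H$ and is a conjugation on each incident edge group, so it extends to an
element of $\Gamma$. Hence $\theta$ has finite order, which forces $B$ to be
cyclic. The same applies to $B'$ in (1). So $G_r$ has rank two, and $H=G_r$.

Now suppose that $g\in R\setminus G_r$, and let $r,z,q$ be the first three
vertices of $[r,gr]$. By Lemma~\ref{lem:tau}(ii), $\tau_{rq}$ is trivial. Since
$G_r=H$ is closed under taking roots, $G_z$ fixes the edge $rz$. So the edges
$rz$ and $qz$ lie in different $F$-orbits. The Dehn twist along $rz$, with $r$
as base vertex, then belongs to $\Gamma_0$ and has $c_q\ne1$. This is a
contradiction, so $R=H$.
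\end{proof}

\begin{proof}[Proof of (ii)]
Rename the basis $a,b,x,t,s,z_1,\dots,z_{n-5}$. Let $\iota$ invert $x$ and fix
the other letters. Put
\[
\begin{aligned}
g&=xaxbx, & w&=\iota(g)^{-1}g=xb^{-1}xa^{-1}x^2axbx,\\
u&=twt^{-1}, & y&=auau^{-1}bu,
\end{aligned}
\]
so that $\iota(w)=w^{-1}$ and $\iota(u)=u^{-1}$, and put
\[
v=y\,\iota(y)=auau^{-1}bu\,au^{-1}aubu^{-1}.
\]
Neither $w$ nor $v$ is a proper power. The subgroup we consider is
\[
H=\langle a,\ b,\ svs^{-1},\ z_1,\dots,z_{k-3}\rangle .
\]
The use of a generator $svs^{-1}$ to impose a symmetry on $u$ is adapted from
an example in \cite{ov}. Define
\[
\alpha\colon t\mapsto tw,\qquad\quad
\beta\colon x\mapsto x^{-1},\quad s\mapsto sy,\quad
z_i\mapsto z_i^{-1}\ (i>k-3),
\]
all other letters being fixed.

\step{Claim A.} {\it $H=\Fix\alpha\cap\Fix\beta$, and $H$ has rank $k$.}
\medskip

Let $K$ be free and let $1\ne c\in K$ not be a proper power. Normal forms show
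that the automorphism $t\mapsto tc$ of $K*\langle t\rangle$ has fixed subgroup
$K*\langle tct^{-1}\rangle$. Now $\beta^2$ sends $s$ to $sv$ and fixes the
other letters. So $L=\Fix\beta^2$ has the basis
\[
a,\ b,\ x,\ t,\ svs^{-1},\ z_1,\dots,z_{n-5}.
\]
Since $\beta(v)=\iota(y)y=y^{-1}vy$, the automorphism $\beta$ fixes
$svs^{-1}$. It fixes or inverts each element of this basis, so
$\Fix\beta=H*\langle t\rangle$.

The automorphism $\alpha$ fixes $u$, and hence $svs^{-1}$. So it acts on $L$ by
$t\mapsto tw$. A reduced word in the basis of $L$ that is fixed by $\alpha$ and
involves $t$ must contain some $tw^jt^{-1}$ with $j\ne0$, and therefore
involves $x$. Claim A follows.

\medskip
Now let $\phi$ be any endomorphism that fixes $H$ pointwise. It fixes $a$ and
$b$, and $\phi(v)$ is conjugate to $v$.

\step{Claim B.} {\it $\phi(u)=u^{\pm1}$.}
\medskip

Let $K=\langle a,b,x\rangle$, and call the letters outside $K$ {\it outer}. As
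$v$ is not conjugate into $K$, we have $\phi(u)\notin K$. Write the reduced
word $\phi(u)$ as $cUd$, where $c,d\in K$ and $U$ begins and ends with outer
letters. Then $\phi(v)$ is conjugate to
\[
(c^{-1}ac)U(dad^{-1})U^{-1}(c^{-1}bc)U(dad^{-1})U^{-1}
(c^{-1}ac)U(dbd^{-1})U^{-1}.
\]
Every bracket is nontrivial, so this word is cyclically reduced once the
brackets are reduced.

The cyclic word $v$ has twelve outer letters, alternately $t$ and $t^{-1}$. The
$K$-syllable after each $t$ is $w^{\pm1}$, and the one after each $t^{-1}$ is
$a$ or $b$. So $U$ has two outer letters, and $U=t^{\epsilon}ht^{-\epsilon}$
with $h\in K$ and $\epsilon=\pm1$. No bracket is $w^{\pm1}$, since the brackets
are conjugate to $a$ or $b$. Hence $\epsilon=1$, $h=w^{\pm1}$, and each bracket
equals $a$ or $b$. It follows that $c$ and $d$ commute with both $a$ and $b$.
So $c=d=1$, which proves Claim B.

\step{Claim C.} {\it If $\phi(u)=u^{-1}$, then $\phi(x)=x^{-1}$.}
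\medskip

In this case $\iota\phi(w)$ is conjugate to $w$. Now call a letter outer if it
is not $a^{\pm1}$ or $b^{\pm1}$. Write $\iota\phi(x)=cXd$, where
$c,d\in\langle a,b\rangle$ and $X$ begins and ends with outer letters. Then $w$
is conjugate to
\[
\prod_{i=1}^{6}X(de_ic),\qquad (e_1,\dots,e_6)=(b^{-1},a^{-1},1,a,b,1).
\]
At most two brackets are trivial, and no two trivial brackets are cyclically
adjacent. The reduced form of $X^2$ has the same first and last letters as $X$,
and at least as many outer letters. So if $X$ has $m$ outer letters, the cyclic
reduction of the product has at least $4m$.

The outer letters of $w$ are six letters $x$. Hence $m=1$ and $X=x$, and the
sequence $(de_ic)$ is a cyclic permutation of $(e_i)$. Comparing the repeated
entries gives $dc=1$. Then $c^{-1}ac=a$ and $c^{-1}bc=b$, so $c=d=1$. This
proves Claim C.

\medskip
If $\phi(u)=u$, then $u\in\Fix\phi$. Otherwise $\phi$ agrees with $\iota$ on
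$\langle a,b,x\rangle$, so $\phi(w)=w^{-1}$ and $\phi(g^{-1})=wg^{-1}$. The
equation $\phi(u)=u^{-1}$ then says that $t^{-1}\phi(t)$ commutes with $w$.
Thus $\phi(t)=tw^j$ for some integer $j$. We compute
\[
\begin{aligned}
\phi(tw^i)&=tw^{2i}w^{-i}=tw^i &&\text{if } j=2i,\\
\phi(tw^ig^{-1})&=tw^{2i-1}w^{-i}wg^{-1}=tw^ig^{-1} &&\text{if } j=2i-1.
\end{aligned}
\]
The elements $u$, $tw^i$ and $tw^ig^{-1}$ lie in $L$ and involve its basis
element $t$, so none of them lies in $H$. In every case $\Fix\phi\ne H$.
\end{proof}

Part (ii) also shows that, for $n\ge5$, the fixed subgroups of single
endomorphisms of $F_n$ are not closed under intersection. We do not know
whether they are when $n=4$.

\end{document}
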